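# The degree of irrationality of K3 surfaces is unbounded

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a complex projective K3 surface of Picard rank one and genus $g$ has degree of irrationality at least $c\,g^{1/4}$, for an absolute constant $c>0$. This proves a conjecture of Bastianelli, De Poi, Ein, Lazarsfeld and Ullery.

## 1. Introduction

All varieties are complex, and all K3 surfaces are projective. The *degree of irrationality* $\operatorname{irr}(S)$ of a surface $S$ is the least degree of a dominant rational map $S\dashrightarrow\mathbb P^2$. Let $S_g$ be a very general polarized K3 surface of genus $g$. Bastianelli, De Poi, Ein, Lazarsfeld and Ullery [BDELU, Conjecture 4.2] conjectured that
$$\limsup_{g\to\infty}\operatorname{irr}(S_g)=\infty .$$

### Previous results

Stapleton [St] proved that $\operatorname{irr}(S_g)=O(\sqrt g)$ and conjectured that this is the true order of growth. Moretti [Mo] and Moretti–Rojas [MR] studied maps given by the primitive linear system. In particular, $\operatorname{irr}(S_g)\le4$ for $g\le14$ [MR]. Ein and Lazarsfeld [EL] showed that the least geometric genus of a pencil on $S_g$ grows like $\sqrt g$, but this does not bound $\operatorname{irr}(S_g)$ from below.

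To my knowledge, the best lower bound was $\operatorname{irr}(S_g)\ge3$ for $g\ge3$, which holds because $S_g$ has no involution (see [BCCD, §3]). In their recent survey, Chen and Martin [CM, §1.2] call the conjecture the main open question on measures of irrationality of K3 surfaces. They note that they know no K3 surface with $\operatorname{irr}\ge4$.

### New results

**Theorem A.** *There is an absolute constant $c>0$ such that every K3 surface $S$ with $\operatorname{Pic}(S)=\mathbb ZH$ and $H^2=2g-2$ satisfies*
$$\operatorname{irr}(S)\ge c\,g^{1/4}\qquad\text{and}\qquad \operatorname{irr}(S)\ge\tfrac1{11}(2g-2)^{1/6}.$$
*In particular, $\operatorname{irr}(S_g)\to\infty$.*

The first bound uses a theorem of Tessera and Tointon on vertex-transitive graphs, and its constant is ineffective. The second bound does not use that theorem. We do not reach Stapleton's conjectural exponent $1/2$.

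Theorem A follows from a result valid in every Picard rank. Put
$$\mu(S)=\min\{L^2: L\in\operatorname{Pic}S,\ L^2>0\},\qquad n(S)=\gcd\{L\cdot L':L,L'\in \operatorname{Pic}S\}.$$
Call a dominant rational map of surfaces *primitive* if its extension of function fields has no proper intermediate field.

**Theorem B.** *There is an absolute constant $C\ge1$ such that the following holds with $B(k)=\min\{Ck^4,(11k)^6\}$. Let $S$ be a K3 surface.*

1. *If there is a primitive map $S\dashrightarrow\mathbb P^2$ of degree $k$, then $\mu(S)\le B(k)$.*
2. *If $k=\operatorname{irr}(S)$, there are a K3 surface $S'$ and a dominant rational map $S\dashrightarrow S'$, of degree $m$ dividing $k$, with $\mu(S')\le B(k/m)$.*
3. *$n(S)\le B(\operatorname{irr}(S))$.*

Theorem A is part 3 with $n(S)=2g-2$. Every even lattice of signature $(1,\rho-1)$ with $\rho\le10$ is the Picard lattice of a K3 surface [Mr, Corollary 2.9]. By rescaling lattices, part 3 therefore shows that $\operatorname{irr}$ is unbounded in each Picard rank $\rho\le10$.

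### Method

The method loosely resembles an argument of Flamini, Knutsen and Pacienza [FKP, §4]. They study a pencil on the normalization of a singular curve on a K3 surface through the adjoint class on the blow-up at the singular points. The pencil produces an auxiliary divisor, and the Hodge index theorem then constrains the Picard lattice.

A map $S\dashrightarrow\mathbb P^2$ of degree $k$ gives a net of curves whose normalizations carry a $\mathfrak g^1_k$. Here neither the class of the curves nor their singularities are bounded in advance. We use the divisors, on the Galois closure, along which two points of the $\mathfrak g^1_k$ collide. The adjoint class controls their self-intersection.

The Hodge index theorem then shows that the two conjugates of the class of the net attached to colliding sheets are close (§3). Primitivity makes all the conjugates close (§4). Hence the trace of this class on the rational target has small square, and this yields a class of small positive square on $S$ (§§5–6).

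The Hodge index theorem was applied to ramification curves on fibre products by Kulikov [Ku], in his work on Chisini's conjecture. Section 5 is a variant of the Noether–Fano method.

We often omit pullbacks from the notation.

## 2. The adjoint class and the trace

In §§2–3, $S$ is a K3 surface and $f:S\dashrightarrow\mathbb P^2$ is dominant of degree $k$. Since $S$ is not rational, $k\ge2$. Let $\ell$ be the class of a line. Let $A\in\operatorname{Pic}S$ be the class of the net without fixed components that defines $f$. It is nef.

Successively blowing up base points gives $X\to S$ and a morphism $f:X\to\mathbb P^2$. With $E_a$ the total exceptional classes,
$$M:=f^*\ell=A-\sum b_aE_a,\qquad K_X=\sum E_a,\qquad b_a\ge1.$$
Let $R\in|K_X+3M|$ be the ramification divisor. Let $R_h\le R$ consist of the components not contracted by $f$, with their multiplicities. Put
$$d=A^2=k+\sum b_a^2,\qquad r=R\cdot M=3k+\sum b_a .$$
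Then
$$k\le d\le r^2. \tag{2.1}$$

**Lemma 2.1.** *We have $M\cdot R_h=r$, $\ A\cdot R_h\le3d$, and $(K_X+2M)\cdot R_h\le5r$.*

*Proof.* The first statement is clear. The second follows from $A\cdot R=3d$ and the nefness of $A$.

An irreducible curve with negative $K_X$-degree is exceptional over $S$, and hence is a $(-1)$-curve equal to some $E_a$. Its $M$-degree is $b_a\ge1$. So the adjoint class $K_X+M$ is nef, and
$$(K_X+2M)\cdot R_h\le (K_X+2M)\cdot(K_X+3M)=K_X^2+5\sum b_a+6k\le5r.\qquad\square$$

By flattening [RG], there is a sequence of point blow-ups $Y\to\mathbb P^2$ such that the main component of $X\times_{\mathbb P^2}Y$ is finite over $Y$. Its normalization $X_Y$ has a finite morphism $\nu:X_Y\to Y$ of degree $k$ and a birational morphism $\pi:X_Y\to S$. Define the *trace*
$$D=\nu_*\pi^*A\in\operatorname{Pic}Y .$$
For $L\in\operatorname{Pic}Y$, put $L_S=\pi_*\nu^*L\in\operatorname{Pic}S$. We may blow up $Y$ further, which replaces $D$ by its pullback.

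**Lemma 2.2.** *The class $D$ is nef, and $K_Y\cdot D\le0$. For $L\in\operatorname{Pic}Y$,*
$$A\cdot L_S=D\cdot L,\qquad L_S^2\ge kL^2 .$$
*If $L_S^2=kL^2$, then $L_S\cdot L'_S=k\,L\cdot L'$ for all $L'\in\operatorname{Pic}Y$.*

*Proof.* Work on a resolution $X''$ of $X_Y$. The projection formula gives $D\cdot L=\pi^*A\cdot\nu^*L=A\cdot L_S$, which also shows that $D$ is nef. The class $K_{X''}-\nu^*K_Y$ is effective, and $\pi^*A\cdot K_{X''}=0$. Hence $K_Y\cdot D\le0$.

Finally, $\nu^*L=\pi^*L_S+E$ with $E$ exceptional over $S$. Thus $kL^2=L_S^2+E^2\le L_S^2$. Equality forces $E=0$, which gives the last assertion. $\square$

## 3. Collision divisors

### 3.1. A base change

Let $\mathbb L$ be the Galois closure of $\mathbb C(S)/\mathbb C(\mathbb P^2)$, with group $G$. The group acts faithfully and transitively on the set $\Omega$ of the $k$ embeddings of $\mathbb C(S)$ into $\mathbb L$ over $\mathbb C(\mathbb P^2)$. This action is primitive exactly when $f$ is primitive.

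Choose a general point $o\in\mathbb P^2$, so that $o\notin f(\operatorname{Supp}R)$. Choose affine coordinates $t,\psi$ in which the lines through $o$ are $t=\text{const}$. By Bertini's theorem, a general such line has irreducible preimage in the normalization of $\mathbb P^2$ in $\mathbb L$. Hence $\mathbb C(t)$ is algebraically closed in $\mathbb L$.

Let $\widetilde X$ be the blow-up of $X$ at the $k$ points over $o$. Its exceptional divisor $E$ is disjoint from $R$. The fibration $t:\widetilde X\to\mathbb P^1$ has
$$K_{\widetilde X/\mathbb P^1}=K_X+2M-E .$$
On the generic fibre, $\psi$ is a map of degree $k$ to $\mathbb P^1$. The closure of its ramification divisor is $R_h$, because no component of $R$ maps onto a line through $o$.

Choose a smooth connected curve $T$ and a finite morphism $T\to\mathbb P^1$, of degree $N$ say, such that all these ramification points are rational over $\mathbb C(T)$. Let $X'$ be the minimal resolution of the normalization of $\widetilde X\times_{\mathbb P^1}T$, and let $\theta:X'\to\widetilde X$ be the natural map.

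Let $R'$ be the closure in $X'$ of the ramification divisor of $\psi$ on the generic fibre of $X'\to T$. Then $\theta_*R'=NR_h$. The components of $R'$ are sections, so they lie in the open set $U\subset X'$ where $X'\to T$ is smooth.

**Lemma 3.1.** *We have $M\cdot R'=Nr$, $\ A\cdot R'\le3Nd$, and $K_{X'/T}\cdot R'\le5Nr$.*

*Proof.* The first two statements follow from Lemma 2.1.

The surface $\widetilde X\times_{\mathbb P^1}T$ is an integral hypersurface in $\widetilde X\times T$ with smooth generic fibre. By adjunction, its dualizing sheaf relative to $T$ is the pullback of $\omega_{\widetilde X/\mathbb P^1}$. Therefore
$$K_{X'/T}=\theta^*K_{\widetilde X/\mathbb P^1}-V,$$
where $V$ is supported in fibres. The pushforward of $V$ to the normalization is the conductor divisor, which is effective. Since the resolution is minimal, $-V$ is nef over the normalization. The negativity lemma [KM, Lemma 3.39] gives $V\ge0$.

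As $R'$ is horizontal, $V\cdot R'\ge0$. Hence $K_{X'/T}\cdot R'\le N(K_X+2M)\cdot R_h\le5Nr$. $\square$

The field $\mathbb L\otimes_{\mathbb C(t)}\mathbb C(T)$ is Galois over $\mathbb C(T)(\psi)$ with group $G$. Choose a smooth projective $G$-equivariant model $W$ of it on which the map $q:W\to Y$ and the $k$ conjugate maps
$$p_i:W\to X'\qquad(i\in\Omega)$$
are morphisms. The $p_i$ are distinct morphisms over $T$, and $\psi\circ p_i$ does not depend on $i$. We let $G$ act so that $p_{\gamma i}\circ\gamma=p_i$. The degrees are
$$\deg p_i=|G|/k,\qquad\deg q=N|G|.$$

### 3.2. The divisors

For $i\ne j$, let $Z_{ij}\subsetneq W$ be the scheme-theoretic preimage of the diagonal under $(p_i,p_j):W\to X'\times_TX'$. Let $\Delta_{ij}$ be the union of those connected components of $Z_{ij}$ that meet $p_i^{-1}(\operatorname{Supp}R')$, with the scheme structure of $Z_{ij}$. Since $p_i=p_j$ on $Z_{ij}$, we have $\Delta_{ij}=\Delta_{ji}$.

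Fix a general fibre $W_0$ of $W\to T$. It is a smooth connected Galois cover of a line, with group $G$. For $z\in W_0$, let $I_z\subset G$ be the stabilizer of $z$.

**Lemma 3.2.**

1. *$p_i(\Delta_{ij})\subset\operatorname{Supp}R'$ as sets.*
2. *$\Delta_{ij}$ is an effective Cartier divisor, possibly zero, and $\Delta_{ij}^2=-p_i^*K_{X'/T}\cdot\Delta_{ij}$.*
3. *The multiplicity of $\Delta_{ij}|_{W_0}$ at $z$ is $\#\{\gamma\in I_z:\gamma i=j\}$.*
4. *For each $i$, we have $\sum_{j\ne i}p_{i*}\Delta_{ij}=(|G|/k)\,R'$.*

*Proof.* (1) We first show that an irreducible curve $\Gamma\subset X'$ which meets $U$ and is not a component of $R'$ is not contained in $p_i(Z_{ij})$.

Let $\Psi:X'\dashrightarrow T\times\mathbb P^1$ be given by the fibration and by $\psi$. It suffices to find $x\in\Gamma$ with an analytic neighbourhood on which $\Psi$ is injective outside a proper analytic subset. Indeed, if $p_i(z)=p_j(z)=x$, then $\Psi p_i=\Psi p_j$ forces $p_i=p_j$ near $z$, which is impossible.

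If $\Gamma$ is horizontal, then $\Psi$ is a local isomorphism at a general point of $\Gamma$, because $\Gamma$ is not in $R'$.

If $\Gamma$ is vertical, it has multiplicity one in its fibre, because it meets $U$. Near a general point of $\Gamma$, take analytic coordinates $(\tau,v)$, where $\tau$ is a local parameter on $T$ and $\Gamma=\{\tau=0\}$. Expand
$$\psi=\sum_{a\ge a_0}c_a(v)\tau^a,$$
with the $c_a$ holomorphic. Since $\psi$ is nonconstant on general fibres, there is a least $b$ for which $c_b$ is nonconstant. The function
$$\widehat\psi=\tau^{-b}\Big(\psi-\sum_{a<b}c_a\tau^a\Big)$$
is holomorphic and restricts to $c_b$ on $\Gamma$. At a point $x\in\Gamma$ where $c_b'\neq0$, the pair $(\tau,\widehat\psi)$ is a coordinate system. So $(\tau,\psi)$ is injective near $x$ away from $\tau=0$. This proves the claim.

Now consider the image under $p_i$ of a connected component of $\Delta_{ij}$. It is a point or a connected curve, and it meets $\operatorname{Supp}R'\subset U$. In the second case, the claim shows that each of its irreducible components that meets $\operatorname{Supp}R'$ lies in $\operatorname{Supp}R'$. By connectedness, all of them do.

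(2) By (1), the map $(p_i,p_j)$ sends a neighbourhood of $\Delta_{ij}$ into $U\times_TU$. There the diagonal is a Cartier divisor with conormal bundle $\omega_{U/T}$. Hence $\Delta_{ij}$ is Cartier and
$$\mathcal O_W(-\Delta_{ij})|_{\Delta_{ij}}\cong p_i^*\omega_{X'/T}|_{\Delta_{ij}}.$$
Taking degrees gives the formula.

(3) On $W_0$, the map $p_i$ is the quotient by the stabilizer $G_i$ of $i$. So $p_i(z)=p_j(z)$ if and only if $j\in I_z\,i$.

Choose a coordinate $s$ at $z$ in which the cyclic group $I_z$ acts by roots of unity. Put $a=|I_z\cap G_i|$ and $e=|I_z|/a$. Then $e$ is the ramification index of $\psi$ at $p_i(z)$, and there is a coordinate $v$ on the fibre at $p_i(z)$ with $v\circ p_i=s^a$.

For each of the $e-1$ elements $j\ne i$ of $I_z\,i$, we have $v\circ p_j=\zeta s^a$ for a root of unity $\zeta\ne1$. Thus $Z_{ij}|_{W_0}$ has multiplicity $a=\#\{\gamma\in I_z:\gamma i=j\}$ at $z$. When such a $j$ exists, $e>1$, so $p_i(z)\in \operatorname{Supp}R'$ and $z\in\Delta_{ij}$.

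(4) By this computation, $\sum_{j\ne i}\Delta_{ij}$ and $p_i^*R'$ both have multiplicity $(e-1)a$ at $z$ on $W_0$. So their horizontal parts agree. The vertical components of both divisors are contracted by $p_i$, because they map into the intersection of $\operatorname{Supp}R'$ with a fibre. Now apply $p_{i*}$. $\square$

### 3.3. The Hodge index inequality

On $\operatorname{NS}(W)_{\mathbb R}$ use the normalized form
$$\langle x,y\rangle=\frac{x\cdot y}{N|G|},$$
so that $\langle\ell,\ell\rangle=1$. By the Hodge index theorem, $\|x\|^2=-\langle x,x\rangle$ defines a Euclidean norm on $\ell^\perp$. The group $G$ acts orthogonally on this space.

Let $A_i=p_i^*A$. These classes are nef, and $\langle A_i,\ell\rangle=\langle A_i,A_i\rangle=d/k$. So we can write
$$\frac kd A_i=\ell+u_i,\qquad u_i\in\ell^\perp,\qquad\|u_i\|^2=1-\frac kd .$$
We have $\gamma u_i=u_{\gamma i}$. Put
$$\bar u=\frac1k\sum_i u_i,\qquad\varepsilon^2=\frac1k\sum_i\|u_i-\bar u\|^2=1-\frac kd-\|\bar u\|^2 .$$

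Since $\nu$ is finite, the norm formula gives $q^*D=\sum_iA_i=d(\ell+\bar u)$. Consequently
$$D^2=d^2\varepsilon^2+kd>0. \tag{3.1}$$

Put $w_{ij}=\langle\Delta_{ij},\ell\rangle\ge0$. The image of $\Delta_{ij}$ in $\mathbb P^2$ avoids $o$, and away from $o$ the bundle $\mathcal O(1)$ is pulled back from the $t$-line. So $\ell\cdot\Delta_{ij}=N\,W_0\cdot\Delta_{ij}$, and Lemma 3.2(3) gives
$$w_{ij}=\frac1{|G|}\sum_{z\in W_0,\ I_z\ne1}\#\{\gamma\in I_z:\gamma i=j\}. \tag{3.2}$$
Sums over $i\ne j$ will always be over ordered pairs.

**Proposition 3.3.** *We have $\sum_{i\ne j}w_{ij}=r$ and*
$$\sum_{i\ne j}w_{ij}^2\,\|u_i-u_j\|^2\le44\,r .$$

*Proof.* Put $\lambda_{ij}=-\langle\Delta_{ij},\Delta_{ij}\rangle$ and $\eta_{ij}=\langle\Delta_{ij},\ell+u_i\rangle\ge0$. For fixed $i$, Lemmas 3.1 and 3.2 give
$$\sum_{j:\,j\ne i}w_{ij}=\frac rk,\qquad\sum_{j:\,j\ne i}\eta_{ij}\le3,\qquad\sum_{j:\,j\ne i}\lambda_{ij}\le\frac{5r}k .$$
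This proves the first assertion, and it shows that $w_{ij}\le r/k$.

Write $\Delta_{ij}=w_{ij}\ell+y_{ij}$ with $y_{ij}\in\ell^\perp$. Then $y_{ij}-w_{ij}u_i=\Delta_{ij}-w_{ij}(\ell+u_i)$, so
$$\|y_{ij}-w_{ij}u_i\|^2=\lambda_{ij}+2w_{ij}\eta_{ij}-\frac kd\,w_{ij}^2\le\lambda_{ij}+\frac{2r}k\,\eta_{ij}.$$
Summing gives $\sum_{i\ne j}\|y_{ij}-w_{ij}u_i\|^2\le11r$. Since $y_{ij}=y_{ji}$ and $w_{ij}=w_{ji}$,
$$w_{ij}^2\|u_i-u_j\|^2\le2\|y_{ij}-w_{ij}u_i\|^2+2\|y_{ji}-w_{ji}u_j\|^2 .$$
Summing once more proves the proposition. $\square$

## 4. Primitive monodromy

We use the following case of a theorem of Tessera and Tointon, which rests on the Breuillard–Green–Tao theory of approximate groups. It is [TT, Corollary 2.5] with $\delta=1/3$ and $\lambda=1/4$.

**Theorem 4.1 (Tessera–Tointon).** *There are absolute constants $h_0\ge2$ and $J$ with the following property. Let $\Gamma$ be a finite connected graph with $k$ vertices and diameter $h$, and let $G\le\operatorname{Aut}\Gamma$ be vertex-transitive. Let $\beta$ be the number of vertices in a closed ball of radius one. If $h\ge h_0$ and $h\ge(k/\beta)^{1/3}$, then $G$ has a normal subgroup $H$ whose orbits have diameter at most $h^{3/4}$ and such that $G/H$ has an abelian subgroup of index at most $J$.*

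Since $h^{3/4}<h$, the subgroup $H$ is intransitive. If $G$ is primitive, it follows that $H=1$, so $G$ itself has an abelian subgroup of index at most $J$.

**Proposition 4.2.** *There is an absolute constant $C_1$ such that, if $f$ is primitive, then*
$$r\varepsilon^2\le132\,k^3\qquad\text{and}\qquad r\varepsilon^2\le C_1k^2 .$$

*Proof.* We may assume $\varepsilon>0$. Then the $u_i$ are distinct, by primitivity. List the distances from one $u_i$ to all the $u_j$ in increasing order:
$$0=\delta_1<\delta_2\le\dots\le\delta_k .$$
The list does not depend on $i$. We have $\sum_s\delta_s^2=2k\varepsilon^2$, so $\delta_k\ge\sqrt2\,\varepsilon$.

For $2\le s\le k$, let $\Gamma_s$ be the graph on $\Omega$ that joins distinct $i,j$ when $\|u_i-u_j\|\le\delta_s$. It is $G$-invariant and has an edge, so it is connected by primitivity. Its closed balls of radius one have at least $s$ vertices. If $h_s$ is its diameter, the triangle inequality gives $h_s\delta_s\ge\sqrt2\,\varepsilon$.

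By Cauchy–Schwarz and Proposition 3.3,
$$r^2=\Big(\sum_{i\ne j}w_{ij}\Big)^2\le44r\sum_{i\ne j}\|u_i-u_j\|^{-2}=44\,rk\sum_{s=2}^k\delta_s^{-2}.$$
Therefore
$$r\varepsilon^2\le22\,k\sum_{s=2}^kh_s^2. \tag{4.1}$$

*The explicit bound.* Take every third vertex on a geodesic of length $h_s$ in $\Gamma_s$. The closed balls of radius one about these vertices are disjoint, so $h_s\le3k/s$. Since $\sum_{s\ge2}s^{-2}<2/3$, inequality (4.1) gives $r\varepsilon^2\le132k^3$.

For the second bound we distinguish two cases.

*Case 1: $G$ has no abelian subgroup of index at most $J$.* Theorem 4.1 gives $h_s\le h_0(k/s)^{1/3}$ for every $s$. Since $\sum_{s\le k}s^{-2/3}\le3k^{1/3}$, inequality (4.1) yields $r\varepsilon^2\le66h_0^2k^2$.

*Case 2: $G$ has an abelian subgroup of index at most $J$.* Then every irreducible complex representation of $G$ has dimension at most $J$.

Put $v_i=u_i-\bar u$, and let $V$ be an irreducible constituent of the complexified span of the $v_i$. A nontrivial normal subgroup of $G$ is transitive, so averaging over it kills every $v_i$. It therefore has no nonzero invariant vector in $V$. Thus $V$ is faithful.

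Let $z$ run over the points of $W_0$ with $I_z\ne1$, and consider
$$\Theta=\frac1{|G|}\sum_z\sum_{\gamma\in I_z}(1-\gamma)\in\mathbb R[G].$$
This element is central, because $I_{\gamma z}=\gamma I_z\gamma^{-1}$. Taking traces shows that it acts on $V$ by the scalar
$$\frac1{|G|}\sum_z|I_z|\,\frac{\operatorname{codim}V^{I_z}}{\dim V}\ \ge\ \frac1{J|G|}\sum_z|I_z|\ \ge\ \frac r{Jk}.$$
The first inequality uses faithfulness. The second follows by summing (3.2) over $i\ne j$.

Write $(\cdot,\cdot)$ for the Euclidean inner product. Using (3.2) again,
$$\sum_{i\ne j}w_{ij}\|u_i-u_j\|^2=2\sum_i(v_i,\Theta v_i)\ge\frac{2r\varepsilon^2}J .$$
By Cauchy–Schwarz and Proposition 3.3, the square of the left side is at most
$$44r\sum_{i\ne j}\|u_i-u_j\|^2=88\,rk^2\varepsilon^2 .$$
Hence $r\varepsilon^2\le22J^2k^2$.

We may take $C_1=\max\{66h_0^2,\,22J^2\}$. $\square$

## 5. A lemma on rational surfaces

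**Lemma 5.1.** *Let $Y$ be a smooth projective rational surface. Let $D\in\operatorname{Pic}Y$ be nef, with $D^2>0$ and $K_Y\cdot D\le0$. After blowing up $Y$ and pulling back $D$, there are classes $L,F,F'\in\operatorname{Pic}Y$ such that:*

1. *$|L|$ contains a net defining a birational map $Y\dashrightarrow\mathbb P^2$;*
2. *$F^2=0$, $\ F\cdot F'=1$, and $D\cdot F\ge0$;*
3. *$(D\cdot L)(D\cdot F)\le10\,D^2$.*

*Proof.* We run the minimal model program with scaling of $D$, using the cone theorem and the classification of extremal rays on surfaces [KM, Chapter 1].

Every $K_Y$-negative extremal ray is spanned by a curve $\Gamma$ with $-K_Y\cdot\Gamma\in\{1,2,3\}$. The ratios $D\cdot\Gamma/(-K_Y\cdot\Gamma)$ lie in $\frac16\mathbb Z_{\ge0}$, so they attain a minimum $\tau_1$. By the cone theorem, $D+\tau_1K_Y$ is nef.

If a minimizing ray is spanned by a $(-1)$-curve, that curve has $D$-degree $\tau_1$. Contract it and repeat. The pushforwards of $D$ and $D+\tau_1K_Y$ are nef, so the next minimum is at least $\tau_1$.

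The process ends on $Y_0=\mathbb P^2$, or on a Hirzebruch surface $Y_0=\mathbb F_n$ whose fibre class $F_0$ spans a minimizing ray. Let $\tau$ be the last minimum and $D_0$ the pushforward of $D$. Then
$$D_0=-\tau K_{Y_0}+bF_0,\qquad b\ge0.$$
For $\mathbb P^2$ we set $b=0$ and omit all terms involving $F_0$. Order the total exceptional classes $e_a$ of $Y\to Y_0$ so that
$$D=D_0-\sum m_ae_a,\qquad K_Y=K_{Y_0}+\sum e_a,\qquad\tau\ge m_1\ge m_2\ge\dots\ge0 .$$
Let $s=K_{Y_0}^2\in\{8,9\}$. After further blow-ups, with $m_a=0$, there are at least $s$ classes $e_a$.

Put $\kappa=-K_Y\cdot D\ge0$. In the Hirzebruch case $D\cdot F_0=2\tau$. Intersecting $D+\tau K_Y=bF_0+\sum(\tau-m_a)e_a$ with $D$ gives
$$D^2=\tau\kappa+2b\tau+\sum_am_a(\tau-m_a). \tag{5.1}$$
All terms on the right are nonnegative.

The class $\Phi=-K_{Y_0}-e_1-\dots-e_s$ satisfies $\Phi^2=0$ and $\Phi\cdot e_1=1$. Its degree has two expressions:
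$$D\cdot\Phi=2b+\sum_{a\le s}(\tau-m_a)=\kappa+\sum_{a>s}m_a .$$
Compare (5.1) with the first expression if $m_s\ge\tau/2$, and with the second if $m_s<\tau/2$. In both cases $D^2\ge\frac\tau2\,D\cdot\Phi$. Using also the term $2b\tau$ of (5.1), we obtain
$$\tau\,D\cdot\Phi\le2D^2,\qquad b\,D\cdot F_0\le D^2. \tag{5.2}$$

Next we choose $L$ with $D\cdot L\le4\tau+2b$. On $\mathbb F_n$, let $\sigma$ be a section with $\sigma^2=-n$.

* On $\mathbb P^2$, take the class of a line. Its $D$-degree is $3\tau$.
* On $\mathbb F_0$, take $\sigma+F_0$. Its $D$-degree is $4\tau+b$.
* On $\mathbb F_n$ with $n\ge1$, take $\sigma+nF_0$. Its $D$-degree is $(n+2)\tau+b$. This is at most $4\tau+2b$, because $D_0\cdot\sigma=(2-n)\tau+b\ge0$.

In each case $|L|$ contains the net spanned by $1,x,y$ for standard coordinates on an open subset $\mathbb A^2\subset Y_0$. So (1) holds.

Let $F$ be whichever of $\Phi$ and $F_0$ has smaller $D$-degree, with $F=\Phi$ if $Y_0=\mathbb P^2$. Take $F'=e_1$ or $F'=\sigma$ accordingly. Then (2) holds, and (5.2) gives
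$$(D\cdot L)(D\cdot F)\le4\tau\,D\cdot\Phi+2b\,D\cdot F_0\le10D^2.\qquad\square$$

## 6. Proof of Theorem B

### Part 1

Let $f:S\dashrightarrow\mathbb P^2$ be primitive of degree $k$. Composing with a Cremona transformation preserves the degree and primitivity. Among all such compositions, choose $f$ with $d=A^2$ minimal.

By Lemma 2.2 and (3.1), Lemma 5.1 applies to the trace $D$. Let $L,F,F'$ be the classes it provides.

The birational net in $|L|$ defines a composition of $f$ with a Cremona transformation. Let $A'\in\operatorname{Pic}S$ be the class of the corresponding net without fixed components. Then $L_S-A'$ is effective, and $A'^2\ge d$ by minimality. The Hodge index theorem gives
$$D\cdot L=A\cdot L_S\ge A\cdot A'\ge\sqrt{A^2\,A'^2}\ge d .$$
By Lemma 5.1 and (3.1),
$$0\le A\cdot F_S=D\cdot F\le\frac{10D^2}{d}=10(d\varepsilon^2+k).$$
Using Lemma 2.2, the Hodge index theorem and (2.1), we get
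$$0\le F_S^2\le\frac{(A\cdot F_S)^2}{d}\le100\Big(\sqrt d\,\varepsilon^2+\frac k{\sqrt d}\Big)^2\le100\big(r\varepsilon^2+\sqrt k\big)^2 .$$

If $F_S^2>0$, this bounds $\mu(S)$. If $F_S^2=0$, Lemma 2.2 gives $F_S\cdot F'_S=k$. Then $(F'_S+jF_S)^2=(F'_S)^2+2jk$ lies in $(0,2k]$ for a suitable integer $j$. In both cases,
$$\mu(S)\le100\big(r\varepsilon^2+\sqrt k\big)^2 .$$

Proposition 4.2 now gives
$$\mu(S)\le(1330k^3)^2<(11k)^6\qquad\text{and}\qquad\mu(S)\le100(C_1+1)^2k^4 .$$
This proves part 1, with $C=100(C_1+1)^2$.

### Part 2

Take $f$ of degree $k=\operatorname{irr}(S)$. Choose a minimal field $\mathbb K$ with $\mathbb C(\mathbb P^2)\subsetneq\mathbb K\subset\mathbb C(S)$, and let $S_1$ be a minimal smooth projective model of it. Then $S_1\dashrightarrow\mathbb P^2$ is primitive, and $S\dashrightarrow S_1$ has degree $m_1<k$ dividing $k$.

By the minimality of $k$, the surface $S_1$ is not rational. Since it is dominated by $S$, it has irregularity zero and Kodaira dimension at most zero. By the classification of surfaces, $S_1$ is a K3 surface or an Enriques surface.

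If $S_1$ is a K3 surface, take $S'=S_1$ and $m=m_1$, and apply part 1.

If $S_1$ is an Enriques surface, let $S'$ be its K3 double cover. The map $S\dashrightarrow S_1$ is defined outside a finite set, whose complement is simply connected. So it lifts to a map $S\dashrightarrow S'$ of degree $m=m_1/2$. The numerical lattice of an Enriques surface contains a hyperbolic plane, and hence a class of square $2$. Thus $\mu(S')\le4\le B(k/m)$.

### Part 3

**Lemma 6.1.** *If $\varphi:S\dashrightarrow S'$ is a dominant rational map of degree $m$ between K3 surfaces, then $n(S)$ divides $m\,n(S')$.*

*Proof.* Let $\Lambda$ and $\Lambda'$ be the transcendental lattices of $S$ and $S'$. Blowing up does not change them. Resolving $\varphi$ therefore gives adjoint maps
$$\varphi^*:\Lambda'\to\Lambda,\qquad\varphi_*:\Lambda\to\Lambda',\qquad\varphi_*\varphi^*=m .$$
The rational Hodge structure $\Lambda_{\mathbb Q}$ is irreducible, so $\varphi^*$ is an isomorphism over $\mathbb Q$. Hence $\varphi^*\varphi_*=m$, and the two surfaces have the same Picard rank $\rho$.

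By adjointness, both maps extend to the dual lattices. So multiplication by $m$ on $Q=\Lambda^\vee/\Lambda$ factors through $Q'=\Lambda'^\vee/\Lambda'$. Thus $mQ$ is a subquotient of the finite abelian group $Q'$, and is therefore isomorphic to a subgroup of $Q'$.

Since $H^2(S,\mathbb Z)$ is unimodular, $Q$ is isomorphic to the cokernel of a Gram matrix of $\operatorname{Pic}S$. By the Smith normal form, $Q$ contains $(\mathbb Z/a)^\rho$ if and only if $a$ divides $n(S)$. The same holds for $Q'$ and $n(S')$.

Take $a=n(S)/\gcd(n(S),m)$. Then $mQ$ contains $(\mathbb Z/a)^\rho$, so $a$ divides $n(S')$. $\square$

With $k$, $S'$ and $m$ as in part 2, the lemma gives
$$n(S)\le m\,n(S')\le m\,\mu(S')\le m\,B(k/m)\le B(k).$$
This completes the proof of Theorem B, and hence of Theorem A. $\blacksquare$

**Remark.** Very general polarized abelian surfaces have degree of irrationality at most $4$, whatever the degree of the polarization [Ch]. This is consistent with the argument above. Those maps factor through the Kummer surface, so they are not primitive. Lemma 6.1 has no analogue for that quotient, which raises the Picard rank by $16$.
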